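\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\nc}{\newcommand}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fb}{\mathfrak b}\nc{\fn}{\mathfrak n}
\nc{\ft}{\mathfrak t}\nc{\fp}{\mathfrak p}\nc{\fm}{\mathfrak m}
\nc{\fgl}{\mathfrak{gl}}\nc{\fso}{\mathfrak{so}}\nc{\fsl}{\mathfrak{sl}}
\nc{\BC}{\mathbb C}\nc{\BB}{\mathbb B}\nc{\CA}{\mathcal A}\nc{\CM}{\mathcal M}\nc{\CP}{\mathcal P}
\nc{\sff}{\mathsf f}\nc{\sfe}{\mathsf e}\nc{\sfv}{\mathsf v}\nc{\eps}{\varepsilon}
\nc{\Ad}{\operatorname{Ad}}\nc{\ad}{\operatorname{ad}}\nc{\tr}{\operatorname{tr}}
\nc{\res}{\operatorname{res}}\nc{\Wh}{\operatorname{Wh}}\nc{\Pf}{\operatorname{Pf}}

\begin{document}

\title[The Ichino--Ikeda formula for shift of argument algebras]{Gelfand--Tsetlin pairs and the Ichino--Ikeda formula for shift of argument algebras}
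\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shift of argument algebras, and more generally Gaudin algebras, have eigenbases labelled by opers. We compute the squared inner products between these eigenbases for the pairs $U(n+1)\supset U(n)$ and $Spin(n+1)\supset Spin(n)$. The answer is an exact analogue of the Ichino--Ikeda formula, with values of $L$-functions replaced by determinants of residues. It holds in every rank, for all highest weights and for all eigenvectors.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Branching of eigenbases}
Feigin, Finkelberg, Frenkel and Rybnikov~\cite{fffr} identified the equivariant cohomology ring of a Laumon space with a quotient of the Gelfand--Tsetlin algebra. They conjectured that its quantum deformation is a quotient of the shift of argument algebra $\CA_\mu$ of~\cite{ry,fft}. The eigenbasis of $\CA_\mu$ is thus a deformation of the Gelfand--Tsetlin basis. It exists for every reductive Lie algebra, and its elements are labelled by monodromy-free opers~\cite{ffr}.

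The Gelfand--Tsetlin basis is defined by its compatibility with restriction from $\fgl_{n+1}$ to $\fgl_n$, or from $\fso_{n+1}$ to $\fso_n$. The deformation destroys this property: an eigenvector of the smaller algebra is now a combination of many eigenvectors of the larger one. In this paper we compute the squared absolute values of the coefficients in terms of the two opers.

\subsection{The Ichino--Ikeda formula}
We work with the Gaudin algebra $\CA_\mu(z_1,\ldots,z_N)$, which is $\CA_\mu$ for $N=1$. Let $K\supset K'$ be $U(n+1)\supset U(n)$, or $Spin(n+1)\supset Spin(n)$ with $n\geq3$. Let $V_s$ be irreducible representations of $K$, and let $V'_s\subset V_s$ be irreducible $K'$-submodules. Put $V=\bigotimes V_s\supset V'=\bigotimes V'_s$. Take real points $z_s$ and a regular Hermitian shift for $K$ whose restriction to $K'$ is also regular. Let $v\in V$ and $v'\in V'$ be unit eigenvectors of the two Gaudin algebras, with opers $\sigma$ and $\sigma'$. Our main result (Theorem~\ref{main} and Corollary~\ref{unitary}) is
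\begin{equation}\label{II}
\frac{|\langle v,v'\rangle|^2}{\dim V'}=\frac{L(\sigma\times\sigma',R)}{L(\sigma,\Ad)\,L(\sigma',\Ad)}.
\end{equation}
Here $R$ is the Rankin--Selberg representation of the dual group. In terms of standard representations it is $\sigma\otimes\sigma'^*\oplus\sigma^*\otimes\sigma'$ in the unitary case and $\sigma\otimes\sigma'$ in the orthogonal case. Each $L$ is an explicit finite determinant, whose entries are Laurent coefficients of flat sections at the points $z_s$ (see~\ref{Lvalues}). Its size does not depend on the highest weights.

Gaudin eigenvectors play the role of automorphic forms in the analytic Langlands correspondence for compact groups~\cite{efk}, and $\langle v,v'\rangle$ is their Gan--Gross--Prasad period~\cite{ggp}. So~\eqref{II} is the counterpart for opers of the formula conjectured by Ichino and Ikeda~\cite{ii}. In particular, the period vanishes exactly when $L(\sigma\times\sigma',R)$ does. We define only these special values, not functions of a complex variable.

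\subsection{Periods of Bethe vectors}
The proof starts from a statement valid for every reductive $\fg$ and every subalgebra $\fh$ complementary to a Borel subalgebra. The Schechtman--Varchenko formula for a Bethe vector stays true when $\fn_-$ is replaced by $\fh$, provided one inserts a correlator of $\fh$-currents at a specific level (Theorem~\ref{general}). For the Gelfand--Tsetlin pairs this is the level of free fermions, so the period is a Pfaffian in the Bethe roots (Theorem~\ref{pfaffian}). These two results hold in Verma modules too, including the universal one of~\cite{fffr}.

We then find the same skew matrix in the de Rham complex of the oper (Proposition~\ref{matrices}). Completeness of the Bethe ansatz is not needed, because every eigenvector is a limit of Bethe vectors of a model with extra marked points (Theorem~\ref{all}). The last section determines the constant.

\subsection{Earlier work}
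We use the theory of Gaudin algebras from~\cite{ffre,ry,fft,ffr} and the Hessian formula for norms of Bethe vectors~\cite{mv,va}. The statements we need are recalled in Section~\ref{setup}.

Determinant formulas for scalar products are classical in rank one; see~\cite{fs} for the Gaudin model. In higher rank, separation of variables gives determinants for overlaps between eigenstates of $\fgl_n$ spin chains of the same rank with different twists~\cite{glr}. There are also formulas for overlaps with integrable boundary states~\cite{go}. We know of no earlier formula like~\eqref{II} for two different ranks. For sheaf-theoretic versions of period formulas see~\cite{bzsv}, and for the Gross--Prasad case see~\cite{cw}.

Several ideas are borrowed. Theorem~\ref{general} is suggested by the Wakimoto construction of Bethe vectors~\cite{ffre}, and its level is the dual level for chiral differential operators on a group~\cite{ag}. Loop group elements were used as generating functions in the Gaudin model by Sklyanin~\cite{sk}. The weights $\beta_k$ of Section~\ref{pairs} are the colors of the spherical variety, cf.~\cite{sw}. The stability condition on the shift is that of Nelson and Venkatesh~\cite{nv}. Proposition~\ref{local} does not involve Gaudin algebras and belongs to the classical calculus of matrix elements~\cite{gg,bl}; we prove it in the normalization we need.

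\section{Gaudin algebras and opers}\label{setup}

\subsection{Notation}
Let $G$ be a connected complex reductive group with Lie algebra $\fg=\fn_-\oplus\ft\oplus\fn$, and let $\fb=\ft\oplus\fn$. The Chevalley generators satisfy $[e_i,f_i]=\alpha_i^\vee$. The anti-involution $x\mapsto x^t$ exchanges $e_i$ and $f_i$ and fixes $\ft$. Elements of $\ft^*$ are extended to $\fg$ by zero on the root spaces.

Fix distinct $z_1,\ldots,z_N\in\BC$ and dominant weights $\lambda_s$ of $G$. Put $V=\bigotimes V_{\lambda_s}$ and $v_+=\bigotimes v_{\lambda_s}$. Let $(\,,)$ be the product of the Shapovalov forms, with $(v_+,v_+)=1$.

The dual group $\check G$ has Cartan subalgebra $\ft^*$, Borel subgroups $\check B\supset\check N$ and $\check B_-$, and Chevalley generators with $[\check e_i,\check f_i]=\alpha_i$. We regard its weights $\beta$ as linear functions on $\ft^*$. Let $(\sfe,2\rho,\sff)$ be the principal triple with $\sff=\sum\check f_i$.

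\subsection{Opers}\label{opers}
An oper is a connection $\nabla=\partial+\sff+\sfv(z)$, with $\sfv$ meromorphic and $\check\fb$-valued, up to $\check N$-valued gauge transformations. It has a unique \emph{canonical form}, in which $\sfv$ commutes with $\sfe$. A \emph{Miura form} is $\partial+\sff-u(z)$ with $u$ valued in $\ft^*$. The gauge transformation from a Miura form to the canonical form has, in principal degree $k$, entries which are homogeneous differential polynomials of degree $k$ in $u$.

Let $\eps=z-z_0$. An oper has \emph{type $\lambda$} at $z_0$ if it has a fundamental solution
\begin{equation}\label{type}
Y=n(\eps)\,\eps^{\lambda}\,k(\eps),\qquad n\in\check N((\eps)),\quad k\in\check G[[\eps]],\quad k(0)=1.
\end{equation}
These are the $\lambda$-regular opers of~\cite[2.9]{fg}. Such a solution is unique up to right multiplication by $\check N$. Indeed, if $Y'=Yg$, then $kgk'^{-1}$ lies in $\check N((\eps))\cap\check G[[\eps]]$, and we can set $\eps=0$.

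\subsection{Bethe vectors}\label{bethe}
Take points $t_1,\ldots,t_M$, distinct from each other and from the $z_s$, with simple roots $\alpha_a=\alpha_{i_a}$ attached. We abbreviate the index $i_a$ to $a$, and write $t_{ab}=t_a-t_b$. For $\mu\in\ft^*$ put
$$u(z)=\mu+\sum_s\frac{\lambda_s}{z-z_s}-\sum_a\frac{\alpha_a}{z-t_a},\qquad \nu=\sum_s\lambda_s-\sum_a\alpha_a .$$
Let $u_a$ be the constant term of $u$ at $t_a$. The \emph{Bethe equations} are $F_a:=\alpha_a^\vee(u_a)=0$. For any Miura form with polar part $-\alpha_a/(z-t_a)$ at $t_a$, the equation $F_a=0$ is equivalent to regularity of the oper at $t_a$~\cite{fr}. In that case the gauge transformation $\exp(-\check e_a/(z-t_a))$ removes the pole.

Let $A=\BC[y_1,\ldots,y_M]/(y_1^2,\ldots,y_M^2)$. Write $\int F$ for the coefficient of $y_1\cdots y_M$ in $F$. Put $D_a=y_a\partial/\partial y_a$ and $F^a=F|_{y_a=0}$. Note that $\int D_aF=\int F$. For $x_1,\ldots,x_M\in\fg$ define
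\begin{equation}\label{loop}
h(z)=1+\sum_{k\geq1}\ \sum_{a_1,\ldots,a_k\text{ distinct}}
\frac{y_{a_1}\cdots y_{a_k}\;x_{a_k}\cdots x_{a_1}}{(z-t_{a_1})\,t_{a_1a_2}\cdots t_{a_{k-1}a_k}} .
\end{equation}
This is the unique solution of
\begin{equation}\label{recursion}
h(z)=1+\sum_a\frac{y_a\,h^a(t_a)\,x_a}{z-t_a}.
\end{equation}
For every $a$ we have
\begin{equation}\label{factor}
h(z)=\Big(1+\frac{y_aX_a}{z-t_a}\Big)h^a(z),\qquad X_a=h^a(t_a)\,x_a\,h^a(t_a)^{-1},
\end{equation}
because taking residues shows that the right hand side also solves~\eqref{recursion}. By induction, $h(z)$ lies in the formal group of the Lie algebra generated by the $x_a$.

The \emph{Bethe vector} is $\BB(t)=\int\bigotimes_s h(z_s)v_{\lambda_s}$ for the choice $x_a=f_a$. Up to the sign $(-1)^M$ this is the formula of~\cite{sv}. It has weight $\nu$, and it makes sense in a product of Verma modules with arbitrary $\lambda_s$.

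\begin{lem}\label{norm}
For any solution of the Bethe equations, $(\BB(t),\BB(t))=\det(-\partial F_a/\partial t_b)$.
\end{lem}

\begin{proof}
For $\mu=0$, arbitrary complex weights and an isolated solution, this is Varchenko's theorem~\cite[Section~5]{va}, written in our normalization of the generators. We reduce to that case by adding marked points.

Compute the norm using two copies $h,\tilde h$ of~\eqref{loop} in independent variables. By the Gauss decomposition of $h^t\tilde h$, a marked point $z'$ of weight $\lambda'$ contributes a factor $\exp\lambda'(\chi(z'))$. Here $\chi$ is a rational $\ft$-valued function with nilpotent coefficients, and $\chi(z)=O(z^{-2})$.

Let $\mu=0$. Add $2M$ points with weights $\delta c_j\rho$, where $\sum c_j/(z-z'_j)$ has value $0$ and derivative $1$ at each $t_a$. The solution becomes nondegenerate for small $\delta\ne0$, and we let $\delta\to0$.

For general $\mu$, replace $\mu$ in $u(z)$ by $\mu\big(1-\prod_a\frac{z-t_a}{z-aZ}\big)$. This gives a model with zero shift and extra points $aZ$ with weights $O(Z)$, for which $t$ is still a solution. Let $Z\to\infty$.
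\end{proof}

\subsection{Gaudin algebras}\label{gaudin}
For $\mu\in\fg^*$, substitute the currents $\mu(x)+\sum_sx^{(s)}/(z-z_s)$ and their derivatives into the generators of the Feigin--Frenkel center. One gets commuting rational functions $S_j(z)$ with values in $U(\fg)^{\otimes N}$, whose coefficients generate $\CA_\mu(z_1,\ldots,z_N)$. The construction is $G$-equivariant. Each $S_j$ is homogeneous when currents and $\partial$ have degree one, and its leading term is a basic invariant $I_j$ of $\fg$. We use the following facts.

\smallskip
(G1) \cite[Theorem~5.7]{fft}. The eigenvalues of the $S_j(z)$ on an eigenvector in $V$ are the coefficients of the canonical form of an oper $\sigma$. It has type $\lambda_s$ at $z_s$ and no other singularities in $\BC$. The function $\sfv$ is finite at $\infty$, and $\sff+\sfv(\infty)$ is conjugate to $-\mu$ if $\mu\in\ft^*$ is regular.

(G2) \cite[Section~6]{fft}. If $t$ solves the Bethe equations, then $\BB(t)$ is zero or an eigenvector with oper $\partial+\sff-u(z)$.

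(G3) \cite[Lemma~2]{ffr}. For real $z_s$ and real $\mu\in\ft^*$ the generators are Hermitian. They are also real, hence symmetric for $(\,,)$. By equivariance and Zariski density, $S_j(z;\mu)^t=S_j(z;\mu^t)$ for all $\mu$.

(G4) \cite[Corollary~2]{ffr}. If $N=1$ and $\mu$ corresponds to $\sum c_if_i$ with all $c_i\neq0$, then $v_\lambda$ is cyclic for $\CA_\mu$ in $V_\lambda$.

\subsection{$L$-values}\label{Lvalues}
Let $R$ be a representation of $\check G$. Let $R_j$ be the eigenspaces of $\rho$, and put $R_+=\bigoplus_{j>0}R_j$. We write $\beta>0$ for the weights of $R_+$, counted with multiplicity, and put $m_\beta=\lceil\beta(\rho)\rceil$ for every weight. We assume that
\begin{itemize}
\item the $j$ are all integers or all in $\frac12+\mathbb Z$;
\item $\beta(\lambda_s)\geq0$ for $\beta>0$, and $\beta(\lambda_s)\leq0$ for the other weights.
\end{itemize}
The adjoint representation always satisfies these conditions.

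The space $R_+$ is the direct sum of the spaces $\sff^k(R_j\cap\ker\sfe)$ with $0\leq k<j$. Define a map $\iota_s$ from $R_+$ to rational functions by
$$\iota_s(\sff^kw)=\frac{k!\,w}{(z-z_s)^{k+1}},\qquad w\in R_j\cap\ker\sfe,\quad 0\leq k<j.$$
Let $\sigma$ be as in (G1), in canonical form. Let $Y_s$ be a solution~\eqref{type} at $z_s$, and put $\res_s\omega=\operatorname{Res}_{z=z_s}Y_s^{-1}\omega$. We define
\begin{equation}\label{L}
L(\sigma,R)=\det\big(\res_s\circ\,\iota_{s'}\big)_{s,s'=1}^N,
\end{equation}
the determinant of an endomorphism of $R_+^N$.

We check that $\res_s\circ\,\iota_{s'}$ takes values in $R_+$. The Gauss decomposition of $k$ in~\eqref{type} gives a local Miura form with $u-\lambda_s/\eps$ regular. In this form $Y_s=\eps^{\lambda_s}k$ with $k\in\check B_-[[\eps]]$. Integrating the triangular system shows that $\eps^{\lambda_s+\rho}k\,\eps^{-\lambda_s-\rho}$ is regular. By~\ref{opers}, in the canonical form we get $Y_s\in\eps^{-\rho}\check G[[\eps]]\eps^{\lambda_s+\rho}$. So if the components $\omega_\beta$ have poles of order at most $m_\beta$, those of $Y_s^{-1}\omega$ have poles of order at most $m_\beta+\beta(\lambda_s)$. This number is nonpositive unless $\beta>0$.

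Another choice of $Y_s$ changes $\res_s$ by a unipotent operator on $R_+$. Hence~\eqref{L} depends only on $\sigma$. For the trivial oper $\partial+\sff$ the matrix is the identity.

\section{Periods of Bethe vectors}

\subsection{Complements to a Borel subalgebra}
Let $\fh$ be a subalgebra with $\fg=\fh\oplus\fb$, and write $\eta=\eta_\fh+\eta_\fb$. For $\lambda\in\ft^*$ let $\hat\lambda\in\fg^*$ be the extension vanishing on $\fh\oplus\fn$. Let $x_i$ be the unique element of $\fh\cap(f_i+\fb)$. It lies in the minimal parabolic $\fp_i=\fb\oplus\BC f_i$, and
\begin{equation}\label{simple}
[x_i,\eta_\fb]_\fh=\hat\alpha_i(\eta)\,x_i\qquad(\eta\in\fg).
\end{equation}
Let $K_\fg$ and $K_\fh$ be the Killing forms, and define the \emph{level}
$$\kappa=\tfrac12K_\fg|_\fh-K_\fh .$$
For $\eta\in\fg$ let $a_\eta$ be the operator $\omega\mapsto[\eta,\omega]_\fh$ on $\fh$. Put
$$c(\eta,\omega)=\tr(a_\eta a_\omega)-\tfrac12K_\fg(\eta,\omega)+\kappa(\eta_\fh,\omega),\qquad\eta\in\fg,\ \omega\in\fh.$$

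\begin{lem}\label{anomaly}
Let $x=x_i$ and $\alpha=\alpha_i$. For all $\eta\in\fg$ and $\omega\in\fh$,
$$c([\omega,\eta],x)+c(\eta,[\omega,x])-c([x,\eta],\omega)=\hat\alpha([\omega,[x,\eta]])-\hat\alpha(\eta)\kappa(x,\omega).$$
\end{lem}

\begin{proof}
By the Jacobi identity it suffices to prove
\begin{align}
c(\eta,x)&=\hat\alpha([x,\eta]),\label{an1}\\
c(\eta,[\omega,x])-c([x,\eta],\omega)&=\hat\alpha([[\omega,x],\eta])-\hat\alpha(\eta)\kappa(x,\omega).\label{an2}
\end{align}
For $\eta\in\fh$ all terms vanish, by the choice of $\kappa$. So let $\eta\in\fb$.

Both $a_\eta$ and $a_x$ preserve $\BC x$, and $a_x$ kills it. Hence $\tr(a_\eta a_x)$ is the trace of $\ad\eta\,\ad x$ on $\fg/\fp_i$. The nilradical of $\fp_i$ is dual to $\fg/\fp_i$, so $c(\eta,x)=-\frac12K_{\fsl_2}(\eta,x)$, computed in the quotient $\fsl_2$ of $\fp_i$. There $x=f+a\alpha^\vee+be$ for some $a,b$. Both sides of~\eqref{an1} equal $-4a$ for $\eta=\alpha^\vee$, and $-2$ for $\eta=e$.

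By~\eqref{simple}, $a_{[x,\eta]}\omega'=[a_x,a_\eta]\omega'+\hat\alpha([\eta,\omega'])x$ for $\omega'\in\fh$. Therefore
$$\tr(a_{[x,\eta]}a_\omega)=\tr(a_\eta a_{[\omega,x]})+\hat\alpha([\eta,[\omega,x]]).$$
In~\eqref{an2} the terms with $K_\fg$ cancel by invariance, and the term with $\kappa$ is given by~\eqref{simple}.
\end{proof}

\subsection{The correlator}
Let $h(z)$ be~\eqref{loop} for the elements $x_a=x_{i_a}\in\fh$. Put $\omega_a=((h^a)^{-1}\partial h^a)(t_a)$. For an $\fh$-module $E$, let $\vartheta_E\in A$ be the determinant of the operator on $E^M$ with diagonal blocks $1$ and off-diagonal blocks $y_ax_a/t_{ab}$.

The function $h(w)^{-1}h(z)$ satisfies~\eqref{recursion} with $\frac1{z-t_a}$ replaced by $\frac{w-z}{(z-t_a)(w-t_a)}$. Iterating this and differentiating at $z=w$ gives
$$h^{-1}\partial h=\sum_{k\geq1}\ \sum_{a_1,\ldots,a_k}\frac{y_{a_1}\cdots y_{a_k}\;x_{a_k}\cdots x_{a_1}}{(z-t_{a_1})\,t_{a_1a_2}\cdots t_{a_{k-1}a_k}\,(t_{a_k}-z)} .$$
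Comparing with the expansion of $\log\det$ in traces, we get $D_a\log\vartheta_E=-y_a\tr_E(x_a\omega_a)$. So $\vartheta:=\vartheta_\fg^{1/2}\vartheta_\fh^{-1}$ is the unique element of $A$ with constant term $1$ such that
\begin{equation}\label{theta}
D_a\log\vartheta=-y_a\,\kappa(x_a,\omega_a)\qquad\text{for all }a.
\end{equation}

\begin{thm}\label{general}
Let $\fg=\fh\oplus\fb$, and let $\mu\in\ft^*$ vanish on $[\fh,\fh]$. Let $t$ solve the Bethe equations, and put $p_a=(u_a-\mu)(x_a)$. Then, in the tensor product of Verma modules with arbitrary highest weights,
$$\BB(t)=\int\vartheta\,\exp\Big(\sum_ap_ay_a\Big)\bigotimes_sh(z_s)v_{\lambda_s}.$$
\end{thm}

\begin{proof}
Put $\Theta=\vartheta\exp(\sum p_ay_a)$, $\Psi=\bigotimes h(z_s)v_{\lambda_s}$ and $\BB'=\int\Theta\Psi$. Since $x_a\in f_a+\fb$, the component of weight $\nu$ in $\BB'$ is $\BB(t)$. So it suffices to show that $\zeta\BB'=\nu(\zeta)\BB'$ for $\zeta\in\ft$.

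Put $\zeta(z)=\Ad h(z)^{-1}\zeta$, $\eta_a=\zeta^a(t_a)$ and $q_a=\hat\alpha_a(\eta_a)$. Near $t_a$ write $\eps=z-t_a$ and drop the index $a$. By~\eqref{factor},
\begin{align*}
\zeta(z)&=\eta-\eps[\omega,\eta]+O(\eps^2)-y\big(\eps^{-1}[x,\eta]-[\omega,[x,\eta]]+O(\eps)\big),\\
h^{-1}\partial h&=\omega+O(\eps)-y\big(\eps^{-2}x-\eps^{-1}[\omega,x]+O(1)\big).
\end{align*}

The rational function $\Ad h(z)\,(\zeta(z)_\fh)$ vanishes at $\infty$. By~\eqref{simple} its polar part at $t_a$ is
$$\eps^{-1}y\,\Ad h^a(t_a)\big([x,\eta_\fh]-[x,\eta]_\fh\big)=-\eps^{-1}q_ay_aX_a .$$
Hence $h(z)\,\zeta(z)_\fh=-\sum_aq_aD_ah(z)$, and
$$\zeta\Psi=\Big(\sum_s\hat\lambda_s(\zeta(z_s))-\sum_aq_aD_a\Big)\Psi .$$
Since $q_a$ does not involve $y_a$, we have $\int q_a\Theta D_a\Psi=\int q_a(\Theta-D_a\Theta)\Psi$. With~\eqref{theta} this gives $\zeta\BB'=\int\Xi\,\Theta\Psi$, where
$$\Xi=\sum_s\hat\lambda_s(\zeta(z_s))+\sum_aq_a\big(-1+y_ap_a-y_a\kappa(x_a,\omega_a)\big).$$

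We claim that $\Xi$ is the sum of the finite residues of
$$\Phi(z)=U(z)(\zeta(z))+c\big(\zeta(z),h^{-1}\partial h\big),\qquad U(z)=\mu+\widehat{u(z)-\mu}\in\fg^*.$$
The residue at $z_s$ is $\hat\lambda_s(\zeta(z_s))$. Let $U_a$ be the constant term of $U$ at $t_a$. The first summand of $\Phi$ has residue
$$-q_a-y\,\hat\alpha([\omega,[x,\eta]])-y\,U_a([x,\eta])$$
at $t_a$. Now $U_a([x,\eta_\fh])=\mu([x,\eta_\fh])=0$. The Bethe equation says that $u_a$ is a character of $\fp_a$, so $u_a([x,\eta_\fb])=0$. The functional $U_a-u_a$ vanishes on $\fb$ and takes the value $-p_a$ on $x$. By~\eqref{simple} we get $U_a([x,\eta])=-p_aq_a$.

The residue of the second summand of $\Phi$ at $t_a$ is $y$ times the left hand side in Lemma~\ref{anomaly}. Adding the two residues proves the claim.

At infinity $h^{-1}\partial h=O(z^{-2})$, and $\mu(\zeta(z))=\mu(\zeta)+O(z^{-2})$ because $\mu([\zeta,\fg])=0$. So the coefficient of $z^{-1}$ in $\Phi$ is $\nu(\zeta)$. Thus $\Xi=\nu(\zeta)$.
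\end{proof}

\subsection{Whittaker normalization}
Let $\mu\in\ft^*$ be regular. Let $\psi\in\fg^*$ take the value $-1$ on each $f_i$, and vanish on $\fb$ and on $[\fn_-,\fn_-]$. There is a unique $g_0\in\exp\fn$ with $\mu\circ\Ad g_0=\mu+\psi$. Define $\Wh(v)=(g_0^{-1}v,v_+)$ for $v\in V$.

\begin{cor}\label{whit}
a) $\Wh(\BB(t))=1$ for every solution of the Bethe equations.

b) $\Wh(v)\ne0$ for every eigenvector $v\in V$ of $\CA_\mu(z_1,\ldots,z_N)$. In particular the eigenspaces are one-dimensional.
\end{cor}

\begin{proof}
a) Apply the theorem to $\fh=\Ad g_0(\fn_-)$. Here $\kappa=0$. The element $x_i=\Ad g_0(f_i)$ lies in $[\fp_i,\fp_i]$, so $p_a=-\mu(x_a)=1$. The functional $\Wh$ is invariant under $\fh$ in each tensor factor.

b) By (G3) it suffices to show that $v_+$ is cyclic for $\CA_{\mu+\psi^t}(z_\bullet)$. We argue as in~\cite[Corollary~5]{ffr}. This algebra is conjugate under the torus to $\CA_{\mu+C\psi^t}(z_\bullet)=\CA_{\mu/C+\psi^t}(Cz_\bullet)$. As $C\to\infty$, the Laurent coefficients of the $S_j$ at $Cz_s$ tend to the generators of $\CA_{\psi^t}$ in the $s$-th factor. Cyclicity is an open condition, so (G4) applies.
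\end{proof}

\section{Gelfand--Tsetlin pairs}\label{pairs}

\subsection{A model for the two pairs}\label{model}
Put $r=2n$ in the \emph{linear case} and $r=n\geq3$ in the \emph{orthogonal case}. Consider the path graph with vertices $0,1,\ldots,r$. In the orthogonal case add the edge $\{r-2,r\}$. Take a space with basis $\psi_0,\ldots,\psi_r$ whose Gram matrix is the adjacency matrix. The subspace $\fm=\langle\psi_1,\ldots,\psi_r\rangle$ is nondegenerate, and so is the whole space in the orthogonal case. To see this, note that deleting a leaf together with its neighbour only changes the sign of the determinant.

We define $\fg=\fg_1\oplus\fg_2$ and $\fh\subset\fso(\fm)$ as follows.
\begin{itemize}
\item In the linear case $\fg_1=\fgl\langle\psi_0,\psi_2,\ldots,\psi_r\rangle$ and $\fg_2=\fgl\langle\psi_1,\psi_3,\ldots,\psi_{r-1}\rangle$. The algebra $\fh\simeq\fgl_n$ is the stabilizer of the even and odd parts of $\fm$.
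\item In the orthogonal case $\fg_1=\fso\langle\psi_0,\ldots,\psi_r\rangle$ and $\fg_2=\fh=\fso(\fm)$.
\end{itemize}
We let $\fh$ act by zero on $\fm^\perp$. This embeds it diagonally in $\fg$. Up to a trivial summand, $\fg_1/\fh\simeq\fm$. Therefore
\begin{equation}\label{fermion}
\kappa(x,x')=\tfrac12\tr_\fm(xx').
\end{equation}

Let $\fb$ be the stabilizer of the two flags defined by $\psi_0,\psi_2,\ldots$ and by $\psi_1,\psi_3,\ldots$; in the orthogonal case omit $\psi_r$. Write a weight as $\sum l_k\epsilon_k$, where $\epsilon_k$ is the character of $\fb$ on the graded piece spanned by $\psi_k$. Put $\beta_k=l_{k-1}-l_k$ for $1\leq k\leq r$, except that $\beta_r=l_{r-2}+l_{r-1}$ in the orthogonal case. The simple coroots are then exactly the sums $\beta_j+\beta_k$ over the edges $\{j,k\}$ with $1\leq j<k$. To such an edge we attach
$$x_{jk}\in\fh,\qquad x_{jk}(w)=(\psi_k,w)\psi_j-(\psi_j,w)\psi_k.$$

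\begin{lem}\label{edges}
a) Let $\alpha_i^\vee=\beta_j+\beta_k$. Then $x_{jk}\in\fp_i\setminus\fb$, and $u(x_{jk})=\beta_k(u)$ for every character $u$ of $\fp_i$.

b) $\fg=\fh\oplus\fb$.
\end{lem}

\begin{proof}
a) Consider an edge $\{k,k+1\}$, with $k\leq r-2$ in the orthogonal case. On the vectors defining the flags, $x_{k,k+1}$ acts by
$$\psi_{k-1}\mapsto-\psi_{k+1},\quad\psi_k\mapsto\psi_k,\quad\psi_{k+1}\mapsto-\psi_{k+1},\quad\psi_{k+2}\mapsto\psi_k,$$
and it kills the others. So it moves only the subspace ending with $\psi_{k-1}$, and $u(x_{k,k+1})=(l_k-l_{k+1})(u)$.

Two edges remain in the orthogonal case. The edge $\{r-2,r\}$ is obtained from $\{r-2,r-1\}$ by exchanging $\psi_{r-1}$ and $\psi_r$. This preserves $\fb$ and changes the sign of $l_{r-1}$. Finally, $x_{r-1,r}$ fixes $\psi_{r-1}$, sends $\psi_{r-2}$ to $\psi_{r-1}-\psi_r$, and kills the earlier vectors. Here $l_{r-2}(u)=0$, so $u(x_{r-1,r})=l_{r-1}(u)=\beta_r(u)$.

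b) By a) and induction on the height of roots, iterated brackets of the $x_{jk}$ span $\fg/\fb$. Also $\dim\fh=\dim\fg/\fb$.
\end{proof}

For any Cartan subalgebra $\ft\subset\fb$ we normalize $f_i$ so that $x_i=x_{jk}$.

\subsection{The Rankin--Selberg representation}\label{RS}
Let $G=GL_{n+1}\times GL_n$ in the linear case. In the orthogonal case let $G$ have weight lattice $\{\lambda:\beta_k(\lambda)\in\mathbb Z\text{ for all }k\}$. Let $H\subset G$ be the connected subgroup with Lie algebra $\fh$.

Let $\Lambda$ be the monoid of weights with all $\beta_k(\lambda)\geq0$. These are the interlacing conditions. By the classical branching rule, $V_\lambda^\fh$ is a line for $\lambda\in\Lambda$, and is zero for the other dominant weights. For finite-dimensional modules we always assume $\lambda_s\in\Lambda$.

Let $R$ be the symplectic representation of $\check G$ with weights $\pm(l_j-l_k)$ in the linear case and $\pm l_j\pm l_k$ in the orthogonal case, where $j<k$ and $k-j$ is odd. From this list one reads off the following properties.
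\begin{itemize}
\item The weights are minuscule and have multiplicity one.
\item The weights of $R_{1/2}$ are $\beta_1,\ldots,\beta_r$, and each Weyl orbit of weights contains one of them.
\item Every $\beta>0$ is a sum of the $\beta_k$, so the conditions of~\ref{Lvalues} hold.
\end{itemize}
Moreover,
\begin{equation}\label{sums}
\sum_{\beta>0}\beta=\sum_{\alpha>0}\alpha^\vee .
\end{equation}

If $\Omega$ is the symplectic form, then $\Omega(\sff w,w')$ is a symmetric form on $R_{1/2}$. It pairs the weight spaces of $\beta_j$ and $\beta_k$ nontrivially exactly when $\beta_j+\beta_k$ is a simple coroot. Our graph is a tree or has a single odd cycle. So all these pairings can be scaled to $1$, and we obtain an isometry $\fm\simeq R_{1/2}$ under which $\psi_k$ has weight $\beta_k$.

\subsection{The period}\label{period}
By Lemma~\ref{edges}b), a Verma module has a unique $\fh$-invariant functional $\xi_\lambda$ with $\xi_\lambda(v_\lambda)=1$. For $\lambda\in\Lambda$ it factors through $V_\lambda$. Put $\xi=\bigotimes\xi_{\lambda_s}$.

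Let $t$ be a Bethe solution. If $\alpha_a^\vee=\beta_j+\beta_k$ with $j<k$, let $P_a=\langle\psi_j,\psi_k\rangle$. Let $\pi_a:\fm\to P_a$ be the orthogonal projection, and let $J_a=\operatorname{diag}(1,-1)$ on $P_a$. Thus $x_a=J_a\pi_a$ on $\fm$. Define a skew-adjoint operator $\CM$ on $\bigoplus_aP_a\simeq\BC^{2M}$ by
\begin{equation}\label{M}
\CM_{aa}=\beta_k(u_a)J_a,\qquad\CM_{ab}=\pi_a/t_{ab}\quad(a\ne b).
\end{equation}
Normalize the Pfaffian by $\Pf(J)=1$, where $J=\bigoplus J_a$.

\begin{thm}\label{pfaffian}
Let $\mu\in\ft^*$ vanish on $\fh$; for example, $\mu=0$. For arbitrary highest weights and every solution of the Bethe equations,
$$\xi(\BB(t))=\Pf\CM,\qquad\text{and hence}\qquad\xi(\BB(t))^2=(-1)^M\det\CM .$$
\end{thm}

\begin{proof}
Theorem~\ref{general} gives $\xi(\BB(t))=\int\vartheta\exp(\sum p_ay_a)$. By Lemma~\ref{edges}, $\CM_{aa}=p_aJ_a$. By~\eqref{fermion} and~\eqref{theta}, $\vartheta=\vartheta_\fm^{1/2}$.

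Regard $\Pf\CM$ as a polynomial $F(p)$ in independent variables $p_a$. It has degree one in each of them, and $F(p)^2=\det(J\CM)$. The off-diagonal blocks of $J\CM$ are $x_a/t_{ab}$, and $x_a\fm=P_a$. Therefore the square of $y_1\cdots y_MF(y_1^{-1},\ldots,y_M^{-1})$ is the determinant defining $\vartheta_\fm$. This polynomial has constant term $1$, so it equals $\vartheta$. Hence $\int\vartheta\exp(\sum p_ay_a)=F(p)$.
\end{proof}

\subsection{Stable shifts}
We call $\mu\in\fh^\perp\subset\fg^*$ \emph{stable} if it is conjugate to a regular weight $\mu_0$ with $\beta(\mu_0)\ne0$ for all weights $\beta$ of $R$. An element of $\fh^\perp\simeq\fg_1^*$ is a matrix of size $n+1$. In the linear case, stability says that the $2n+1$ eigenvalues of this matrix and of its corner of size $n$ are distinct. The next lemma is standard, cf.~\cite[Section~14]{nv}.

\begin{lem}\label{conj}
Two stable elements which are conjugate under $G$ are conjugate under $H$. If $\mu$ is stable, every Borel subalgebra containing its centralizer is $H$-conjugate to the $\fb$ of~\ref{model}.
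\end{lem}

\begin{proof}
Use $H$ to make the corner a fixed diagonal matrix. What remains is a vector $b\in\fm$ and, in the linear case, a diagonal entry determined by the trace. The characteristic polynomial determines the products $b_jb_{-j}$ of opposite weight coordinates, and these are nonzero by stability. If $\fm$ has a zero weight, the Pfaffian determines $b_0$. So $b$ is determined up to the maximal torus of $H$.

Let $\fb'$ contain the centralizer of $\mu$. Then $\mu|_{\fb'}$ is a weight $\mu_0$. Its extension $\hat\mu_0$, formed using $\fb$, lies in $\fh^\perp$ and is conjugate to $\mu$. An element of $H$ taking $\hat\mu_0$ to $\mu$ takes $\fb$ to $\fb'$, since $\mu_0$ is regular.
\end{proof}

So for stable $\mu$ we may assume that its centralizer is a Cartan subalgebra $\ft\subset\fb$. We do so from now on.

\section{$L$-values of eigenvectors}

\subsection{The de Rham complex}\label{derham}
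Let $G$ and $R$ be as in~\ref{Lvalues}, with $\beta(\mu)\ne0$ for $\beta>0$. Let $\sigma$ be the oper of a Bethe solution $t$.

For $i=0,1$ let $C^i$ be the space of rational $R_+$-valued functions which vanish at $\infty$ and have poles only at the $z_s$, of order at most $m_\beta-1+i$ in the component of weight $\beta$. The canonical form of $\nabla$ maps $C^0$ to $C^1$.

Now pass to the Miura form $\partial+\sff-u$. By~\ref{opers} the conditions at $z_s$ and $\infty$ are unchanged. By~\ref{bethe}, regularity at $t_a$ becomes the condition of lying in $\exp(\check e_a/\eps)R_+[[\eps]]$.

In the Miura form, $\nabla$ acts on functions with values in $R/R_{\leq0}$, which we identify with $R_+$. Define $Q^i\supset C^i$ by enlarging the lattice at each $t_a$ to the image of $\exp(\check e_a/\eps)R[[\eps]]$ in $R_+((\eps))$. This lattice is stable under $\nabla$, so $\nabla Q^0\subset Q^1$.

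The space $C^i$ consists of the sections of a sum of line bundles of degrees at least $-1$. Hence $Q^0/C^0$ and $Q^1/C^1$ are both equal to the sum over $a$ of the quotients of the two lattices. Let $\CM_R$ be the endomorphism of this space induced by $\nabla$.

With the notation $(m)_k=m(m+1)\cdots(m+k-1)$, put
$$\gamma_R(\lambda_\bullet,\nu)=\prod_{\beta>0}\frac{(-\beta(\mu))^{\beta(\nu)}}{\prod_s(m_\beta)_{\beta(\lambda_s)}}.$$

\begin{prop}\label{reduction}
$L(\sigma,R)=\gamma_R(\lambda_\bullet,\nu)\det\CM_R$.
\end{prop}

\begin{proof}
Define $Q_d^i\supset Q^i$ by allowing growth $O(z^{d-1})$ at infinity, with $d$ large. Let $X$ be $C$ or $Q_d$, and put $E=R_+^N$. Taking leading coefficients at the $z_s$ identifies $X^1/X^0$ with $E$. For $C$, the change of gauge alters this identification by a unipotent map. The map $\res=(\res_s):X^1\to E$ kills $\nabla X^0$. On $Q_d$ we compute it modulo $R_{\leq0}$, using the $\check B_-$-valued solutions $Y_s$.

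For a linear map $\iota:E\to X^1$, let $\Delta(X,\iota)$ be the determinant of
$$\nabla\oplus\iota:\ X^0\oplus E\to X^1\simeq X^0\oplus E .$$
Suppose $\nabla$ is injective on $X^0$. Then both $\Delta(X,\iota)$ and $\det(\res\circ\,\iota)$ are multiples of the determinant of $E\to X^1/\nabla X^0$, the first with a nonzero coefficient. So
$$\det(\res\circ\,\iota)=\delta(X)\,\Delta(X,\iota),$$
where $\delta(X)$ is independent of $\iota$. This number is multiplicative in filtrations.

\emph{Computation of $\delta(Q_d)$.} Filter $R/R_{\leq0}$ by $\check B_-$-submodules with one-dimensional quotients. For large $d$ the graded piece of weight $\beta$ consists of all sections of the corresponding line bundle. Multiply it by $\prod_s(z-z_s)^{-\beta(\lambda_s)}\prod_a(z-t_a)^{\beta(\alpha_a)}$. Then:
\begin{itemize}
\item $\nabla$ becomes $\partial-\beta(\mu)$, which is injective on rational functions;
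\item the lattice at $t_a$ becomes $\BC[[\eps]]$, the only $\nabla$-stable lattice;
\item the order of the pole at $z_s$ is at most $k_s+i$, where $k_s=m_\beta-1+\beta(\lambda_s)$;
\item the polynomial part has dimension $d-\beta(\nu)$.
\end{itemize}
After rescaling $\res_s$ and the leading coefficient by the same constant, we have $\res_s\omega=\operatorname{Res}e^{-\beta(\mu)\eps}\omega$. Partial fractions split the complex. The polynomial part contributes $(-\beta(\mu))^{\beta(\nu)-d}$ to $\delta$. For the polar part at $z_s$ take $\iota(1)=\eps^{-1}$; then $\res\circ\,\iota=1$ and $\Delta=k_s!$. So
$$\delta(Q_d)=\prod_{\beta>0}\frac{(-\beta(\mu))^{\beta(\nu)-d}}{\prod_s(m_\beta-1+\beta(\lambda_s))!}.$$

\emph{Computation of $\Delta$.} Now let $\iota=(\iota_s)$ be the map of~\ref{Lvalues}. It takes values in $C^1$. On $Q_d/Q$ the operator $\nabla$ is triangular with diagonal entries $-\beta(\mu)$. Hence
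$$\Delta(Q_d,\iota)=\Delta(C,\iota)\,\det\CM_R\,\prod_{\beta>0}(-\beta(\mu))^d .$$
We compute $\Delta(C,\iota)$ in the canonical form. The map $\sff\oplus\iota:C^0\oplus E\to C^1$ is an isomorphism. Relative to it, $\partial$ and $\sfv$ strictly raise the principal degree. So $\Delta(C,\iota)$ does not depend on $\sfv$, and we may take $\sfv=0$. Then $\res\circ\,\iota=1$, and the computation of polar parts above gives $\Delta(C,\iota)=\prod_{\beta>0}(m_\beta-1)!^N$. Multiplying the formulas proves the proposition.
\end{proof}

\begin{prop}\label{matrices}
a) For every $G$ we have $\det\CM_{\Ad}=(-1)^M\det(-\partial F_a/\partial t_b)$.

b) For a Gelfand--Tsetlin pair and the representation $R$ of~\ref{RS}, the operator $\CM_R$ is the operator $\CM$ of~\eqref{M}.
\end{prop}

\begin{proof}
a) Let $\mathfrak u_a$ be the nilradical of the minimal parabolic of $\check\fg$ attached to $i_a$. Both lattices at $t_a$ contain the summand $\exp(\ad\check e_a/\eps)\mathfrak u_a[[\eps]]$. The other summand is $\check e_a\BC[[\eps]]$ for $C$ and $\eps^{-2}\check e_a\BC[[\eps]]$ for $Q$. So the component of principal degree one of $\phi\in Q^0$ is
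$$\sum_j\phi^j(z)\,\check e_j=\sum_a\Big(\frac{A_a}{(z-t_a)^2}+\frac{B_a}{z-t_a}\Big)\check e_a,$$
and $(A_a,B_a)$ are coordinates on $Q^0/C^0$.

For $j\ne i_a$, the component of $\phi$ along $[\check e_a,\check e_j]$ has polar part $\phi^j(t_a)/\eps$ at $t_a$. We have $[\check f_j,[\check e_a,\check e_j]]=\alpha_a^\vee(\alpha_j)\check e_a$ and $\alpha_a^\vee(u)=-2\eps^{-1}+\eps\,\partial F_a/\partial t_a+O(\eps^2)$. Hence the component of $\nabla\phi$ along $\check e_a$ has polar part
$$\frac{B_a}{\eps^2}+\frac1\eps\Big(-\frac{\partial F_a}{\partial t_a}A_a+\sum_{b\ne a}\alpha_a^\vee(\alpha_b)\Big(\frac{A_b}{t_{ab}^2}+\frac{B_b}{t_{ab}}\Big)\Big).$$
So $\CM_{\Ad}=\left(\begin{smallmatrix}0&1\\-\partial F/\partial t&*\end{smallmatrix}\right)$.

b) Since $R$ is minuscule, $\check e_a^2=0$, and $\check e_aR_{-1/2}$ is the plane $P_a\subset R_{1/2}$. The quotient of the two lattices at $t_a$ is identified with $P_a$ by the residue of the component in $R_{1/2}$. For $\phi\in Q^0$ we have $\phi_{1/2}=\sum_aw_a/(z-t_a)$ with $w_a\in P_a$. Its constant term at $t_a$ is $c_a=\sum_{b\ne a}w_b/t_{ab}$. By the description of the lattice, $\phi_{3/2}$ has residue $\check e_ac_a$ there. So the residue of $(\nabla\phi)_{1/2}$ at $t_a$ is
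$$-u_aw_a+\alpha_ac_a+\sff\check e_ac_a=-u_aw_a+\check e_a\sff c_a .$$
The operator $\check e_a\sff$ on $R_{1/2}$ is self-adjoint, has image $P_a$, and is the identity on $P_a$. So it equals $\pi_a$. Finally, the Bethe equation $\beta_j(u_a)+\beta_k(u_a)=0$ shows that $-u_a$ acts on $P_a$ as $\beta_k(u_a)J_a$.
\end{proof}

\begin{thm}\label{all}
Let $\mu\in\ft^*$ be regular, and let $v\in V$ be any eigenvector of $\CA_\mu(z_1,\ldots,z_N)$, normalized by $\Wh(v)=1$. Let $\sigma$ be its oper and $\nu=\sum\lambda_s-\sum d_i\alpha_i$ its weight. Put $M=\sum d_i$.

a) For every reductive $G$,
$$L(\sigma,\Ad)=(-1)^M\gamma_{\Ad}(\lambda_\bullet,\nu)\,(v,v).$$

b) For a Gelfand--Tsetlin pair and stable $\mu$,
$$L(\sigma,R)=(-1)^M\gamma_R(\lambda_\bullet,\nu)\,\xi(v)^2.$$
In particular, $\xi(v)\neq0$ if and only if $L(\sigma,R)\neq0$.
\end{thm}

\begin{proof}
For Bethe vectors, combine the last two propositions with Lemma~\ref{norm}, Theorem~\ref{pfaffian} and Corollary~\ref{whit}a). We reduce the general case to this one.

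\emph{Step 1: Miura forms of $\sigma$.} The connection has trivial monodromy, and at $\infty$ it has a double pole with regular semisimple leading term. The monodromy at $\infty$ is the product of two Stokes multipliers, lying in opposite unipotent groups, and an element of the torus~\cite{bo}. So all three factors are trivial. Hence there is a fundamental solution $Y=P(z)e^{\mu z}$ with $P$ rational.

By~\eqref{type}, the map $z\mapsto Y(z)^{-1}\check B$ extends to a holomorphic curve $\Gamma:\BC\to\check G/\check B$. By the oper condition, each translate $g^{-1}\Gamma$ meets the open $\check B_-$-orbit~\cite{fr}. The Gauss decomposition of $Y(z)g$ in $\check N\check B_-$ then gives a Miura form $\partial+\sff-u^g$ of $\sigma$. Here $u^g$ is the logarithmic derivative of the torus factor.

The poles of $u^g$ are simple. Its residue at a point is $\lambda-\sum k_i\alpha_i$, where $\lambda$ is the type of $\sigma$ there and the $k_i$ are the intersection multiplicities of $g^{-1}\Gamma$ with the Schubert divisors. For $g=1$, the function $u^1-\mu$ is rational and vanishes at $\infty$.

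We have $S_j(z)=I_j(\mu)+z^{-1}dI_j(\mu)+O(z^{-2})$, where the elements $dI_j(\mu)$ span $\ft$ and act diagonally on $V$. Comparing with the Miura form, we find $u^1=\mu+\nu/z+O(z^{-2})$.

Fix a closed disc $\mathbb D$ centred at $0$ whose interior contains the $z_s$ and the poles of $u^1$. By Sard's theorem there is a sequence $g\to1$ such that $g^{-1}\Gamma$ is transversal to all $\check B_-$-orbits and maps the $z_s$ into the open one. By Hurwitz's theorem and the maximum principle, on $\mathbb D$ we have
$$u^g=\mu+\sum_s\frac{\lambda_s}{z-z_s}-\sum_{a=1}^M\frac{\alpha_a}{z-t_a}+\varphi(z).$$
Here $\sum\alpha_a=\sum d_i\alpha_i$, the $t_a$ are distinct from each other and from the $z_s$, and $\varphi$ is holomorphic and tends to $0$ uniformly. Since $\sigma$ is regular at $t_a$, the function $u^g$ satisfies the Bethe equation there.

\emph{Step 2: extra marked points.} Choose a basis $\varpi_1,\varpi_2,\ldots$ of $\ft^*$ consisting of dominant weights; in case b) take them in $\Lambda$. Write $\varphi=\sum_k\varpi_kE_k'/E_k$ with $E_k\to1$ on $\mathbb D$. Fix a large integer $\ell$, and let
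$$q=\prod_a(z-t_a)^2\prod_s(z-z_s)^\ell,\qquad D=\deg q.$$
Let $\bar E_k$ be the polynomial of degree less than $D$ congruent to $E_k$ modulo $q$. By Hermite's integral formula, $\bar E_k\to1$. Put $T_k=\bar E_k+(kZ)^{-D}q$, where $Z\to\infty$ so slowly that $\bar E_k(Zw)\to1$. Then $T_k(Zw)\to1+(w/k)^D$. So the zeros of the $T_k$ tend to infinity, and so do all the distances between them.

Place $V_{\varpi_k}$ at each zero of $T_k$, and let $V^*_{\rm aux}$ denote the tensor product of these extra modules. Its highest vector is denoted $v_{\rm aux}$. The function
$$\tilde u^g=u^g-\varphi+\sum_k\varpi_kT_k'/T_k$$
is the function $u$ of the enlarged model. The difference $\tilde u^g-u^g$ vanishes at the $t_a$, vanishes to order $\ell-1$ at the $z_s$, and tends to $0$ on $\mathbb D$. So $t$ solves the Bethe equations of the enlarged model. Let $\BB_g\in V\otimes V^*_{\rm aux}$ be its Bethe vector and $\sigma_g$ its oper.

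\emph{Step 3: the limit of the vectors.} On $\mathbb D$, the operators $S_j(z)$ of the enlarged model tend to those acting on $V$, and their eigenvalues on $\BB_g$ tend to those of $\sigma$. By Corollary~\ref{whit}b), any limit point of the lines $\BC\BB_g$ lies in $v\otimes V^*_{\rm aux}$. Comparing weights, it is the line of $v\otimes v_{\rm aux}$. Since $\Wh(\BB_g)=1=\Wh(v)$, we get $\BB_g\to v\otimes v_{\rm aux}$.

\emph{Step 4: the limit of the determinants.} On the functions occurring in~\eqref{L}, the map $\res_s$ depends only on a jet of a local Miura form, of order bounded in terms of $\lambda_s$ and $R$. So for large $\ell$ we may take the same $\res_s$ for $\sigma_g$ as for $\sigma$. Near an extra point, $\tilde u^g$ tends to $\mu+\varpi_k/\eps$. The blocks of~\eqref{L} which join an extra point to any other point tend to $0$.

Therefore $L(\sigma_g,R)$ tends to $L(\sigma,R)$ times the product of the values of $L$ on the one-point opers $\partial+\sff-\mu-\varpi_k/\eps$. These values are $\gamma_R(\varpi_k,\varpi_k)$, by Proposition~\ref{reduction} with $M=0$. They are exactly the nonzero factors by which $\gamma_R$ changes when the model is enlarged. The same holds for $\Ad$. So both formulas pass to the limit.
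\end{proof}

\section{The Ichino--Ikeda formula}

\subsection{Projectors}
We consider a Gelfand--Tsetlin pair and a stable $\mu$. For $\lambda\in\Lambda$ let $\Pi_\lambda$ be the $H$-equivariant projector of $V_\lambda$ onto $V_\lambda^\fh$. Put $\Pi=\bigotimes\Pi_{\lambda_s}$.

By (G3) and Corollary~\ref{whit}b), the eigenvalue of an eigenvector $v$ is algebraically simple if and only if $(v,v)\ne0$. In that case its spectral projector is $\Pi_v=v\,(v,\cdot)/(v,v)$, and we put
$$\CP(v)=\tr(\Pi\,\Pi_v)=(\Pi v,v)/(v,v).$$
This number does not depend on the choice of $\fb\supset\ft$ or on any normalization. For $N=1$ write $\CP(\lambda)=\CP(v_\lambda)$. It is nonzero, because both $\fb$ and the opposite Borel subalgebra are complementary to $\fh$ by Lemma~\ref{conj}.

\begin{prop}\label{local}
$\CP(\lambda)=\gamma_R(\lambda,\lambda)/\gamma_{\Ad}(\lambda,\lambda)$ for all $\lambda\in\Lambda$.
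\end{prop}

\begin{proof}
Let $\chi(\lambda)$ be the left hand side divided by the right hand side. We show that $\chi$ is multiplicative, and then that it is trivial.

\emph{Step 1.} Fix $\varpi\in\Lambda$. For a weight $\eta$ of $V_\varpi$, let $\mathrm{pr}_\eta$ project $V_\lambda\otimes V_\varpi$ onto its isotypic component of highest weight $\lambda+\eta$. Put
$$b_\eta(\lambda)=\tr\big((\Pi_\lambda\otimes\Pi_\varpi)\,\mathrm{pr}_\eta\big).$$
These projectors are orthogonal for a compact form of $G$ compatible with $H$, so $0\leq b_\eta\leq1$. Also $b_\eta(\lambda)=0$ if $\lambda+\eta\notin\Lambda$. The operator $\mathrm{pr}_\varpi(\Pi_\lambda\otimes\Pi_\varpi)\mathrm{pr}_\varpi$ equals $b_\varpi(\lambda)\Pi_{\lambda+\varpi}$. Evaluating on the highest vector gives
\begin{equation}\label{b}
\CP(\lambda)\CP(\varpi)=b_\varpi(\lambda)\,\CP(\lambda+\varpi).
\end{equation}

The algebra $U(\fg_1)^\fh$ is generated by the centers of $U(\fg_1)$ and $U(\fh)$~\cite{kn}, and $U(\fg)=U(\fg_1)\oplus U(\fg)\fh$. So each element of $U(\fg)^\fh$ acts on $V_\lambda^\fh$ by a polynomial in $\lambda$ invariant under the dot action of the Weyl group. Taking a partial trace over $V_\varpi$, we see that $\tr((\Pi_\lambda\otimes\Pi_\varpi)C)$ is such a polynomial for every central $C\in U(\fg)$. Whenever the denominator is nonzero,
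$$\mathrm{pr}_\eta=\prod_{\eta'\ne\eta}\frac{C-C(\lambda+\eta')}{C(\lambda+\eta)-C(\lambda+\eta')}.$$
Hence $b_\eta$ is given by a rational function, and $b_{w\eta}(w\cdot\lambda)=b_\eta(\lambda)$. Taking the quadratic Casimir for $C$ shows that for $\eta=\varpi$ this function gives the right value on all of $\Lambda$.

A polar divisor of $b_\eta$ must be one on which $\lambda+\eta$ is dot-conjugate to some other $\lambda+\eta'$, necessarily by a reflection. For $\eta=\varpi$ these are the hyperplanes $\alpha^\vee(\lambda+\rho)=-k$ with $\alpha>0$ and $0\leq k<\alpha^\vee(\varpi)$. At a generic point of such a hyperplane only one $\eta'$ is involved. The corresponding factor vanishes to first order for generic $C$, since it does so for the Casimir. So the poles are at most simple.

The function $b_\eta$ vanishes on the hyperplanes $\beta_j(\lambda)=k$ for $0\leq k<-\beta_j(\eta)$, because $\Lambda$ meets each of them in a Zariski dense set. Given $\beta>0$, write $\beta=-w^{-1}\beta_j$ and take $\eta=w\varpi$. We find that $b_\varpi$ vanishes on the hyperplanes $\beta(\lambda)+m_\beta+k=0$ for $0\leq k<\beta(\varpi)$. Therefore
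$$b_\varpi(\lambda)=c(\lambda)\,\frac{\prod_{\beta>0}(\beta(\lambda)+m_\beta)_{\beta(\varpi)}}{\prod_{\alpha>0}(\alpha^\vee(\lambda+\rho))_{\alpha^\vee(\varpi)}}$$
with a polynomial $c$. By~\eqref{sums} the fraction has degree zero. Since $b_\varpi$ is bounded on $\Lambda$, the polynomial $c$ is constant. Now~\eqref{b} shows that $\chi(\lambda+\varpi)/\chi(\lambda)$ does not depend on $\lambda$. As $\chi(0)=1$, the function $\chi$ is multiplicative.

\emph{Step 2.} By Lemma~\ref{conj}, $\chi(\lambda)$ depends on $\mu$ only through the weight $\mu|_\fb$, and the dependence is rational. So we may assume that this weight, again denoted $\mu$, lies in $\Lambda$ and has all $\beta_k(\mu)>0$.

Fix a compact form of $G$ compatible with $H$. Choose $w$ in the $G$-orbit of the highest vector of $V_\mu$ at which $|\xi_\mu(w)|/\|w\|$ is maximal. Then $\|w\|$ is minimal along $Hw$, so the functional $x\mapsto\langle xw,w\rangle/\|w\|^2$ vanishes on $\fh$. It is conjugate to $\mu$. By Lemma~\ref{conj} we may assume that it equals $\mu$ and that $\fb$ is the stabilizer of $\BC w$. Then weight spaces are orthogonal, so $0<\CP(\lambda)\leq1$.

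Since $\xi_{k\mu}$ is the restriction of $\xi_\mu^{\otimes k}$, the number $\CP(k\mu)$ is the maximum of $\|\Pi_{k\mu}v\|^2$ over the unit vectors $v$ in the orbit of the highest vector. It is at least the average, which is $1/\dim V_{k\mu}$.

For $\lambda$ in the interior of $\Lambda$, Stirling's formula and~\eqref{sums} give
$$\lim_{k\to\infty}\frac{\log\CP(k\lambda)}k=\log\chi(\lambda)+I(\lambda),$$
$$I(\lambda)=\sum_{\beta>0}\beta(\lambda)\log\frac{\beta(\mu)}{\beta(\lambda)}-\sum_{\alpha>0}\alpha^\vee(\lambda)\log\frac{\alpha^\vee(\mu)}{\alpha^\vee(\lambda)}.$$
By homogeneity and continuity, $\log\chi+I\leq0$ on the open real cone spanned by $\Lambda$, with equality at $\lambda=\mu$. By~\eqref{sums} the differential of $I$ vanishes at $\mu$. So the linear function $\log\chi$ has a critical point, and is zero.
\end{proof}

\begin{thm}\label{main}
Let $(\fg,\fh)$ be a Gelfand--Tsetlin pair, let $\mu$ be stable, let $z_1,\ldots,z_N\in\BC$ be distinct, and let $\lambda_s\in\Lambda$. Let $v\in V$ be an eigenvector of $\CA_\mu(z_1,\ldots,z_N)$ with oper $\sigma$. Its eigenvalue is algebraically simple if and only if $L(\sigma,\Ad)\neq0$, and in that case
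$$\tr(\Pi\,\Pi_v)=\frac{L(\sigma,R)}{L(\sigma,\Ad)}.$$
\end{thm}

\begin{proof}
The first claim follows from Theorem~\ref{all}a).

There is an anti-automorphism $\jmath$ of $\fg$ which preserves $\fh$ and differs from $x\mapsto x^t$ by an inner automorphism. In the linear case take transposition of matrices. In the orthogonal case take $x\mapsto-x$, composed if necessary with conjugation by a reflection of $\fm$. The functional $\mu\circ\jmath$ vanishes on $\fh$ and is conjugate to $\mu$. By Lemma~\ref{conj} we can change $\jmath$ by an element of $H$ so that it fixes $\mu$. Then $\jmath(x)=\Ad(a^{-1})x^t$ for some $a$ in the maximal torus.

The form $(aw,w')$ is contravariant for $\jmath$. So $\Pi$ is self-adjoint for it, and $(a\Pi w,w)$ is a constant multiple of $\xi(w)^2$. Comparing $w=v$ with $w=v_+$ gives
$$\CP(v)=\prod_s\CP(\lambda_s)\,\prod_i\alpha_i(a)^{d_i}\;\frac{\xi(v)^2}{(v,v)}.$$
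By Theorem~\ref{all} and Proposition~\ref{local}, this becomes
\begin{equation}\label{almost}
\CP(v)=\prod_iC_i^{\,d_i}\;\frac{L(\sigma,R)}{L(\sigma,\Ad)},
\end{equation}
where the nonzero numbers $C_i$ depend only on $\mu$ and $\fb$. In particular the theorem holds for the highest vector with respect to any Borel subalgebra containing $\ft$.

Now take $N=1$, a weight $\lambda\in\Lambda$ with $\alpha_i^\vee(\lambda)=1$, and $v=f_iv_\lambda$. This is the highest vector for another Borel subalgebra containing $\ft$. So $\CP(v)=L(\sigma,R)/L(\sigma,\Ad)\neq0$. Comparison with~\eqref{almost} gives $C_i=1$.
\end{proof}

\begin{cor}\label{unitary}
Formula~\eqref{II} holds for all distinct real $z_s$, for every Hermitian shift which is regular together with its restriction, and for all unit eigenvectors $v$ and $v'$. In particular its right hand side is nonnegative, and for every $\sigma'$ we have the first moment identity
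$$\sum_\sigma\frac{L(\sigma\times\sigma',R)}{L(\sigma,\Ad)}=\frac{L(\sigma',\Ad)}{\dim V'},$$
where the sum runs over the spectrum of the Gaudin algebra of $K$ on $V$.
\end{cor}

\begin{proof}
Both spectra are simple by (G3) and Corollary~\ref{whit}b). Let $\mu_1$ be the shift and $\mu'$ its restriction. Then $\mu=(\mu_1,-\mu')$ vanishes on $\fh$. By (G3), the vector $v\otimes\langle\cdot,v'\rangle\in V\otimes V'^*$ is an eigenvector for $\mu$. Its oper is the product of $\sigma$ and the contragredient of $\sigma'$, so $R$ has the description given in the introduction.

The operator $\Pi$ is the orthogonal projector onto the line spanned by the inclusion $V'\to V$, a vector of squared norm $\dim V'$. So for stable $\mu$, Theorem~\ref{main} is exactly~\eqref{II}.

Stable shifts are dense among Hermitian ones. The gauge transformation $n$ in~\eqref{type} can be chosen to depend polynomially on the oper~\cite[2.9]{fg}, so the $L$-values are continuous. The denominators are nonzero by Theorem~\ref{all}a). The general case follows by continuity. The last identity is Parseval's equality for $v'$.
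\end{proof}

\subsection{An example}
Take $U(3)\supset U(2)$, $N=1$, $z_1=0$, and the vector representations. Let the shift have eigenvalues $5,3,0$, and let its corner have eigenvalues $4,1$. The two lowest vectors correspond to the Bethe roots $-\frac15,-\frac13,-\frac8{15}$, attached to the edges $\{1,2\},\{2,3\},\{3,4\}$. The graph is bipartite, so the Pfaffian is a determinant:
$$\xi(\BB)=\det\begin{pmatrix}-17/2&-15/2&0\\-15/2&-21/2&5\\3&5&-4\end{pmatrix}=-32.$$
Also $(\BB,\BB)=45^2$ and $\gamma_R/\gamma_{\Ad}=45/64$. So~\eqref{II} gives $|\langle v,v'\rangle|^2=32/45$. This agrees with the direct computation of the eigenvectors of the Hermitian matrix and of its corner.

\end{document}
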